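\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Abundance in mixed characteristic]{Abundance for semi-log canonical pairs in mixed characteristic}
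\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,B)$ be a semi-log canonical pair of any dimension, flat over a Dedekind domain of mixed characteristic with perfect residue fields, whose closed fibres have positive log canonical threshold. We show that if $K_X+B$ is nef, and semiample in characteristic zero, then it is semiample. Resolution of singularities is not assumed, and all residue characteristics are allowed. Combined with log abundance in characteristic zero, this gives abundance for locally stable families in every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The abundance conjecture predicts that the log canonical divisor of a minimal model is semiample. Over fields of characteristic zero, a proof for log canonical pairs of every dimension is given in the recent preprint \cite{OAI}. For progress on threefolds in positive characteristic, see \cite{BWX,Qin}.

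In mixed characteristic, Bernasconi, Brivio and Stigant \cite{BBS} proved the conjecture for klt threefolds over a positive-dimensional excellent base with residue characteristics $p>5$. Posva \cite[Theorem 4.3]{Pos} proved it for locally stable families of semi-log canonical (slc) surfaces over arithmetic curves. Both proofs depend on the dimension. The first runs the minimal model program of \cite{BMP}, which needs resolution of singularities, and the second starts from abundance on the closed fibres.

Here we prove a theorem for slc pairs in all dimensions and all residue characteristics.

\begin{theorem}[Theorem \ref{t-abundance}]\label{t-main}
Let $R$ be a Dedekind domain with fraction field $K$ of characteristic zero, whose closed points have perfect residue fields of positive characteristic. Let $\pi\colon X\to T$ be a projective morphism of quasi-projective $R$-schemes, with $X$ flat over $R$. Let $(X,B)$ be an slc pair with $\bQ$-boundary such that
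\begin{itemize}
\item[$(*)$] for every closed point $s\in\Spec R$ there is $\varepsilon>0$ for which $(X,B+\varepsilon X_s)$ is slc.
\end{itemize}
If $K_X+B$ is $\pi$-nef and $K_{X_K}+B_K$ is $\pi_K$-semiample, then $K_X+B$ is $\pi$-semiample.
\end{theorem}

Condition $(*)$ holds with $\varepsilon=1$ for locally stable families. It also holds if no log canonical centre lies in a closed fibre and the pairs $(X,B+X_s)$ have log resolutions after normalisation. In particular it holds for all klt threefolds \cite{CP,CJS}. Thus Theorem \ref{t-main} is an arithmetic counterpart, for nef divisors, of the theorem of Hacon and Xu on extending good minimal models from an open subset of the base \cite{HX13}.

The assumption on $X_K$ is an instance of abundance in characteristic zero. We obtain the following statement, which depends on \cite{OAI} only when $\dim X_K\ge4$.

\begin{corollary}[Corollary \ref{c-abundance}]
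Let $\pi\colon X\to T$ and $(X,B)$ be as in Theorem \ref{t-main}, satisfying $(*)$. If $K_X+B$ is $\pi$-nef, then it is $\pi$-semiample.
\end{corollary}

The proof does not use the minimal model program in mixed characteristic. Let $L$ be a Cartier multiple of $K_X+B$. In characteristic $p$, semiampleness of $L$ follows from two properties of the total space of $L^{-1}$: chains of complete curves stay away from infinity, and a Seshadri-type inequality holds (Proposition \ref{p-criterion}). If either fails, we construct valuations of bounded log discrepancy whose valuation ideals have arbitrarily small normalised colength, and this contradicts $(*)$. These valuations come from the following convexity statement, in which $R$ is complete with uncountable algebraically closed residue field.

\begin{proposition}[Theorems \ref{t-convex} and \ref{t-approx}]
Let $P$ be a normal integral scheme, flat and quasi-projective over $R$, and let $\Delta\geq0$ satisfy $K_P+\Delta\sim_\bQ0$. Suppose that $\cA=H^0(P,\cO_P)$ has fraction field $K(P)$. Let $v_1,\dots,v_m$ be divisorial valuations with $v_1(p)>0$, and suppose that some real valuation is at least $\sum v_j$ on $\cA$. Then there is such a valuation which, for every $\delta>0$, is a limit of divisorial valuations of log discrepancy less than $\sum A_{P,\Delta}(v_j)+\delta$.
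\end{proposition}

In characteristic zero, convexity along geodesics between valuations is due to Xu and Zhuang \cite{XZ}; see also \cite{BLXZ}. Their proof rests on the summation formula of Musta\c t\u a and Takagi \cite{Mus,Tak}. We follow this idea with the $+$-stable sections of \cite{BMP}, for which a summation formula comes from Bhatt's vanishing theorem \cite{Bha}. Log discrepancies of real valuations were defined through trace maps by Canton \cite{Can} in characteristic $p$, and our estimates for derivations are related to Temkin's K\"ahler seminorm \cite{Tem}. The non-normal case follows the pattern of Koll\'ar's gluing theory \cite{Kol13,HX16}.

\begin{remark}
Theorem \ref{t-main} falls short of the full conjecture because of $(*)$. We do not treat log canonical centres inside closed fibres, and we do not prove that a klt pair satisfies $(*)$ when no log resolution is available. In dimension three and for $p>5$, the theorem of \cite{BBS} also allows real coefficients and more general bases than ours.
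\end{remark}

\section{Preliminaries}

\subsection{Notation}\label{s-notation}

\begin{enumerate}
\item We follow \cite{Kol13} for pairs and their singularities. Log canonicity is tested on all prime divisors of all normal birational models. A demi-normal pair is slc if its normalisation, with the conductor added to the boundary, is lc.

\item Unless stated otherwise, $R$ is from now on a complete DVR with uniformiser $\varpi$, fraction field $K$ of characteristic zero, and uncountable algebraically closed residue field $k$ of characteristic $p>0$.

\item Let $F/K$ be a finitely generated extension of transcendence degree $d$, and put $n=d+1$. A \emph{model} of $F$ is a normal integral quasi-projective $R$-scheme $Y$ with function field $F$. Its canonical sheaf $\omega_Y=\omega_{Y/R}$ is a subsheaf of $\omega_F=\bigwedge^d\Omega_{F/K}$.

\item A \emph{valuation} of $F$ is real-valued and non-negative on $R$. We say \emph{Krull valuation} when the rank is arbitrary. A \emph{semivaluation} on a ring may take the value $\infty$ on non-zero elements. Sets of (semi)valuations carry the topology of pointwise convergence. A valuation $w$ is \emph{vertical} if $w(\varpi)>0$, and \emph{divisorial} if $w=c\ord_E$ for some $c>0$ and a prime divisor $E$ on a model. The value of $w$ on a $\bQ$-Cartier divisor is computed at its centre. We write $\ord_y$ for the $\fm_y$-adic order at a point $y$.

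\item For a line bundle $L$ on a scheme $Z$, put $U(Z)=\Spec_Z\bigoplus_{m\ge0}L^m$, and let $\bar U(Z)$ be the $\mathbb P^1$-bundle compactifying it. Its zero and infinity sections are $N_0$ and $N_\infty$, so that $N_\infty-N_0\sim L$. We usually omit pullbacks from the notation.

\item Families $(w_i)$ are indexed by a set with a non-principal ultrafilter. Limits, and the words \emph{almost all}, refer to this ultrafilter.
\end{enumerate}

\subsection{Log discrepancies without resolutions}

\begin{lemma}\label{l-basechange}
\begin{enumerate}
\item[(a)] Let $(X,\Delta)$ be lc, let $X'\to X$ be smooth, and let $N$ be a relative snc divisor on $X'$. Then $(X',\Delta+N)$ is lc.
\item[(b)] Let $R_0$ be a DVR of mixed characteristic with perfect residue field. There is a regular, faithfully flat extension $R_0\to R$, with $R$ as in \S\ref{s-notation}, such that flat lc pairs over $R_0$ remain lc over $R$.
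\end{enumerate}
\end{lemma}

\begin{proof}
(a) A divisorial valuation of $K(X')$ restricts to a divisorial or trivial valuation of $K(X)$. After base change to the valuation ring of this restriction, the crepant boundary has snc support and coefficients at most one.

(b) Let $R_1$ be the strict henselisation of $R_0[t_i^{1/p^\infty}]_{(\varpi)}$, with uncountably many variables $t_i$, and let $R$ be its completion. The ring $R_1$ is a filtered union of DVRs essentially smooth over $R_0$. A divisor over $X_{R_1}$ descends, with its discrepancy, to one of them, so the pair is lc over $R_1$ by (a). A vertical divisor over $X_R$ appears on the normalised blow-up of an ideal containing a power of $\varpi$, and therefore comes from $R_1$. For the other divisors, use a log resolution of the generic fibre.
\end{proof}

\begin{lemma}\label{l-flag}
Let $E$ be a prime divisor over a model $Y$, let $W$ be a proper irreducible closed subset of its centre, and let $\Theta\neq0$ be a rational pluricanonical form. Some projective birational model over $Y$ has a regular point $\gamma\in E$ of codimension two, lying over the generic point of $W$, at which $E\cup\operatorname{Supp}\dv\Theta$ is snc.
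\end{lemma}

\begin{proof}
Take a model on which $E$ appears, blow up a subvariety of $E$ mapping onto $W$, and normalise. Now $E$ has a point of codimension one over the generic point of $W$. Apply embedded resolution to the two-dimensional local ring at this point \cite{Lip}, and spread out.
\end{proof}

\subsection{Izumi inequalities}

For a $K$-derivation $\theta$ of $F$, put
\[
\|\theta\|_w=\sup_{f\neq0}\big(w(f)-w(\theta f)\big).
\]
We call $w$ \emph{bounded} if $\|\theta\|_w<\infty$ for all $\theta$. It suffices to check this on a basis of derivations. Divisorial valuations are bounded, since a non-zero multiple of $\theta$ preserves the valuation ring.

\begin{lemma}\label{l-polynomial}
Let $R\subset R_1\subset F$ be a DVR with uniformiser $\varpi$, let $z_1,\dots,z_e\in F$ be algebraically independent over $R_1$, and put $\fn=(\varpi,z)\subset R_1[z]$. Let $w$ be a valuation that is non-negative on $R_1$, and suppose that for some $0<c\le C$
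\[
w(\fn)\ge c,\qquad w(p)\le C,\qquad w(\partial f/\partial z_j)\ge w(f)-C\quad(f\in R_1[z]).
\]
Then $w\le(2C^2/c)\ord_\fn$ on $R_1[z]$.
\end{lemma}

\begin{proof}
Write $f=\sum f_\beta z^\beta$ and $\psi(\lambda)=\min_\beta\{w(\partial^\beta f/\beta!)+\lambda|\beta|\}$. As $w(\beta!)\le C|\beta|$, we have $w(f)\le\psi(2C)$. As $\partial^\beta f/\beta!\in R_1[z]$, we have $\psi(2C)\le(2C/c)\psi(c)$. Taylor's formula
\[
f_\beta=\sum_\gamma\binom{\beta+\gamma}{\beta}(-z)^\gamma\,\frac{\partial^{\beta+\gamma}f}{(\beta+\gamma)!}
\]
gives $\psi(c)\le\min_\beta\{w(f_\beta)+c|\beta|\}\le C\ord_\fn f$.
\end{proof}

Izumi's theorem \cite{Ree,HS} says that a divisorial valuation centred at the closed point of an excellent normal local domain is bounded above by a multiple of the $\fm$-adic order. We need an extension of it.

\begin{lemma}\label{l-izumi}
Let $w$ be divisorial, or bounded and vertical. Let $y$ be a specialisation of its centre on a model $Y$. Then $w\le C\ord_y$ on $\cO_{Y,y}$ for some $C$.
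\end{lemma}

\begin{proof}
If $w=\ord_E$ is not centred at $y$, apply Lemma \ref{l-flag} to $W=\overline{\{y\}}$. Then $\ord_E\le\ord_\gamma$ on $\cO_{Y,y}$, and $\ord_\gamma$ is divisorial with centre $y$. So the divisorial case follows from Izumi's theorem.

Let $w$ be bounded and vertical, with centre $\zeta$, and put $O=\cO_{Y,\zeta}$. Lift a transcendence basis of $\kappa(\zeta)/k$ to elements $x_j\in O$, put $R_1=R[x]_{(\varpi)}$, and choose a system of parameters $(\varpi,z)$ of $O$. The normal domain $\widehat O$ is finite over $\widehat R_1[[z]]$. Extend $w$ by continuity to a semivaluation on $\widehat O$. Lemma \ref{l-polynomial} gives $w\le C'\ord_\fn$ on $\widehat R_1[[z]]$. Since $f\in O$ divides its norm,
\[
w(f)\le C'\ord_\fn(\operatorname{Norm}f)\le C''\ord_\zeta f.
\]
The last step is Izumi's theorem for the finitely many extensions of $\ord_\fn$ to $\widehat O$. Finally, $\ord_\zeta$ is bounded by a divisorial valuation centred at $\zeta$, and the first case applies.
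\end{proof}

\begin{lemma}\label{l-curve}
Let $N$ be a Cartier divisor on a model $Y$, let $\Gamma\subset Y_k$ be a complete integral curve, and let $y,y'\in\Gamma$ be closed points. There is $C$ such that, for all $m\geq 0$ and $0\ne f\in H^0(Y,mN)$,
\[
\mult_y\Gamma\cdot\ord_yf\le m(N\cdot\Gamma)+C\ord_{y'}f.
\]
\end{lemma}

\begin{proof}
Choose a projective birational model on which $\fm_y$ defines a Cartier divisor $G$ and some prime divisor $E$ maps onto $\Gamma$. Let $H$ be very ample on it. A section of $\cO(E+jH)$ not vanishing along $E$, for $j\gg0$, gives a Cartier divisor $E'\le E$ with coefficient one along $E$. The Cartier divisor
\[
(f=0)-(\ord_yf)\,G-(\ord_Ef)\,E'
\]
is effective and does not contain $E$. So its degree on $H^{n-2}\cdot E$ is non-negative. This cycle pushes forward to $e\Gamma$ with $e>0$, and $G$ has degree $e\mult_y\Gamma$ on it. We conclude by applying Lemma \ref{l-izumi} to $\ord_E$ and $y'$.
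\end{proof}

\subsection{Semiampleness criteria}

We use the following known results.

\begin{theorem}\label{t-known}
\begin{enumerate}
\item[(a)] \cite{Kee} A nef line bundle on a projective $k$-scheme is semiample if it is semiample on the union of the subvarieties on which it is not big. For a nef and big line bundle on a variety, this union is a proper closed subset.
\item[(b)] \cite[\S2.4]{BBS} A line bundle on a normal projective variety is semiample if its pullback under a proper surjection is.
\item[(c)] \cite[Lemma 2.17]{CT} Let $f$ be an equidimensional projective contraction from a normal variety to a smooth one. An $f$-nef line bundle that is trivial on the generic fibre is $\bQ$-linearly equivalent to a pullback.
\item[(d)] \cite[Theorem 1.2]{Wit} Let $X\to T$ be a projective morphism of $R$-schemes of finite type. A line bundle is semiample over $T$ if it is semiample over $T_K$ and on $X_t$ for every $t\in T_k$.
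\end{enumerate}
\end{theorem}

In (d) it suffices to check closed points $t$. Indeed, on a subvariety of $T_k$ the formation of sections of each $L^m$ commutes with base change over a dense open set. As $k$ is uncountable, these open sets have a closed point in common.

Let $L$ be a nef line bundle on a projective $k$-scheme $Z$. We call a subset of $\bar U(Z)$ \emph{confined} if its closure is disjoint from $N_\infty$. A \emph{leaf} is an equivalence class of closed points of $U(Z)$, two points being equivalent if a chain of confined curves joins them. A confined curve $\Gamma$ has $N_0\cdot\Gamma\le0$, so it is contained in $N_0$ or disjoint from it.

\begin{proposition}\label{p-criterion}
Suppose that every leaf is confined, and that one of the following holds:
\begin{enumerate}
\item[(a)] $L$ becomes semiample after a projective surjection $Z'\to Z$;
\item[(b)] for each closed $x\in U(Z)$ there is $\alpha>0$ such that every curve $\Gamma\subset\bar U(Z)$ with $N_\infty\cdot\Gamma<\alpha\mult_x\Gamma$ is confined.
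\end{enumerate}
Then $L$ is semiample.
\end{proposition}

\begin{proof}
Assume (a). The map from $U(Z')$ to $Q'=\Spec H^0(U(Z'),\cO)$ is proper with connected fibres, and $Q'$ is of finite type. The image $\cE_1\subset Q'\times Q'$ of $U(Z')\times_{U(Z)}U(Z')$ is proper, hence finite, over both factors. So are its iterated compositions $\cE_j$.

An equivalence class of $\bigcup\cE_j$ lies in the image of the preimage of a leaf. It is therefore finite, because leaves are confined and $Q'$ is affine. Hence the increasing constructible sets $\{q:\cE_j(q)=\cE_{j+1}(q)\}$ cover the closed points of $Q'$. By uncountability of $k$ and Noetherian induction, one of them is everything. Thus $\bigcup\cE_j$ is a finite equivalence relation. In characteristic $p$ such a relation has a finite quotient map $Q'\to Q$ \cite[Theorem 6]{Kol12}, and $Q$ is affine by Chevalley's theorem.

Let $z'\in Z'$ be a closed point over $z\in Z$. Some function on $Q$ is non-constant on the line of $U(Z')$ over $z'$. Its pullback is constant on the fibres of $U(Z')\to U(Z)$, so a $p$-power of it descends to $U(Z)$, by $h$-descent for the perfected structure sheaf \cite[Theorem 4.1]{BS}. One of the homogeneous components of positive degree is a section of a power of $L$ that does not vanish at $z$.

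Assume (b). The hypotheses pass to closed subschemes. By Noetherian induction and case (a), we may assume that $Z$ is integral and that $L$ is semiample on all proper closed subschemes. If $L$ is big, apply Theorem \ref{t-known}(a).

Otherwise the nef divisor $N_\infty$ has top self-intersection $L^{\dim Z}=0$, so all its Seshadri constants vanish. By (b), confined curves cover $U(Z)$. Using the Hilbert scheme, an alteration \cite{dJ} and normalisation, we get an equidimensional contraction $\mathcal C\to V$ onto a smooth projective variety, and a surjection $\mathcal C\to\bar U(Z)$ sending the general fibre onto a confined curve. This curve avoids $N_0$ and $N_\infty$, so $L$ is trivial on the generic fibre. By Theorem \ref{t-known}(c), $L|_{\mathcal C}$ is $\bQ$-linearly the pullback of some $L_V$.

The preimage in $\mathcal C$ of a hyperplane section of $Z$ surjects onto $V$, and $L$ is semiample on it. So $L_V$ is semiample by Theorem \ref{t-known}(b); compare \cite[\S3]{BBS}. We conclude by case (a).
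\end{proof}

\subsection{Descent to a model of the generic ample model}

\begin{lemma}\label{l-descent}
Let $X$ be a model, projective over an affine $R$-scheme $T$ of finite type. Let $L$ be a nef Cartier divisor with $L_K$ semiample. There are models $Y$ and $Z$, projective over $T$, a birational map $Y\to X$ that is an isomorphism over $K$, a contraction $Y\to Z$, and a nef $\bQ$-Cartier divisor $D$ on $Z$, such that $D_K$ is ample and $L\sim_\bQ D$ on $Y$.
\end{lemma}

\begin{proof}
Call a normalised blow-up \emph{admissible} if its ideal contains a power of $\varpi$. Blowing up the base ideal of a multiple of $L$ gives a contraction $g\colon Y_0\to Z_0$ with $mL\sim g^*M+\Phi$. Here $M$ is ample, and $\Phi$ is $g$-nef and supported in the special fibre. It suffices to show that $\Phi$ descends to an admissible blow-up $Z$ of $Z_0$. We then take $Y$ to be the normalised graph.

\step{Step 1. If $O$ is a valuation ring of characteristic zero and $y_1,y_2\in Y_0(O)$ have the same image in $Z_0$, then $y_1^*\Phi=y_2^*\Phi$.}
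We must compare two Cartier divisors on the normalisations of the horizontal components of $Y_0\times_{Z_0}Y_0$, so we may assume that $O$ is a DVR. The fibres of $g$ are geometrically connected. After a finite extension of $O$, we may therefore assume that $y_1,y_2$ are sections of a regular projective $O$-curve with connected fibres that maps to $Y_0\times_{Z_0}\Spec O$. On this curve $\Phi$ is vertical and nef. By Zariski's lemma it is a rational multiple of the closed fibre, which proves the claim.

\step{Step 2.}
Let $\nu$ be a Krull valuation of $K(Y_0)$ centred in the special fibre, with centre $c$ on $Z_0$. The valuation ring $O_\nu/\bigcap_j\varpi^jO_\nu$ determines a point $z\in(Z_0)_K$ and a valuation ring of $\kappa(z)$, with value group $\Gamma_z$. We call this pair the \emph{shadow} of $\nu$. Two valued extensions of $\kappa(z)$ embed in a common one. So Step 1, applied also to a closed point of $g^{-1}(z)$, shows that $\nu(\Phi)$ lies in $\Gamma_z\otimes\bQ$ and depends only on the shadow.

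Write $l\nu(\Phi)=\nu(f_1)-\nu(f_2)$ with $l>0$, $f_j\in\cO_{Z_0,c}$ and $\nu(f_j)\le N\nu(\varpi)$ for some $N$. Extend the ideals $(f_j,\varpi^N)$ to ideals of $Z_0$ containing $\varpi^N$, and blow them up. We get a vertical $\bQ$-Cartier divisor $G$ on an admissible blow-up such that $\nu'(\Phi-G)=0$ whenever $\nu'$ and $\nu$ have the same shadow. This applies if they have the same centre on every admissible blow-up of $Z_0$, as one sees by blowing up the ideals $(f,f',\varpi^N)$ for all $f,f'\in\cO_{Z_0,c}$ and all $N$.

The Riemann--Zariski space of $Y_0$ is compact in the constructible topology. The conditions $\nu'(\Phi-G)\neq0$, and that $\nu'$ have a given centre on a given blow-up, are closed in it. Hence there is one admissible blow-up $Z$ such that $\nu'(\Phi-G)=0$ for all $\nu'$ with the same centre on $Z$ as $\nu$. On the normalised graph, $\Phi=G$ over an open neighbourhood of this centre.

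By quasi-compactness, finitely many of these neighbourhoods account for all $\nu$. On a common admissible blow-up the corresponding divisors $G$ agree on overlaps, since their pullbacks do. They glue to the required divisor.
\end{proof}

\section{Convexity of log discrepancies}

In this section we fix $F/K$, an integer $r>0$, and $0\ne\Theta\in\omega_F^{\otimes r}$. The log discrepancy of a divisorial valuation with respect to the sub-boundary $-\frac1r\dv\Theta$ is
\[
A(c\ord_E)=c\big(1+\tfrac1r\ord_E\Theta\big).
\]

\subsection{Log discrepancies of real valuations}

Let $Y'$ run over the projective models of the finite subextensions of $\bar F/F$. We identify a $\bQ$-Cartier divisor $M$ on one of them with its pullbacks, which are eventually Cartier. Put
\[
\mathbf H^i(M)=\varinjlim H^i_{Y'_k}\big(Y',\cO(-M)\big),\qquad
\Omega(M)=\varprojlim H^0\big(Y',\omega_{Y'}(M)\big),
\]
where the inverse limit is taken along trace maps. By Grothendieck and local duality, $\Omega(M)$ is the Matlis dual of $\mathbf H^n(M)$. Bhatt's vanishing theorem (\cite{Bha}, \cite[Corollary 3.7]{BMP}) says that, for $M$ big and semiample and $i<n$, every class in $H^i_{Y'_k}(Y',\cO(-M))$ dies on a finite cover. Thus
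\begin{equation}\label{e-bhatt}
\mathbf H^i(M)=0\qquad\text{for $i<n$ and $M$ big and semiample.}
\end{equation}
We have $\Omega(M)\subset\Omega(M')$ if $M\le M'$, and $g\,\Omega(M)=\Omega(M-\dv g)$ for $g\in\bar F^\times$.

If $M$ is defined on a model of $F$, let $\mathbf B^0(M)\subset\omega_F$ be the image of $\Omega(M)$; compare the $+$-stable sections of \cite{BMP}. For $0\neq\eta\in\mathbf B^0(M)$ and any prime divisor $E$ on a model of $F$,
\begin{equation}\label{e-trace}
\ord_E\eta+\lceil\ord_EM\rceil\ge0.
\end{equation}

The next lemma consists of versions of Skoda's theorem and of the generation results in \cite{BMP}.

\begin{lemma}\label{l-koszul}
\begin{enumerate}
\item[(a)] If $s_1,\dots,s_m$ generate $\cO(G)$ on some $Y'$, and $M-jG$ is big and semiample for $0\le j\le m$, then $\Omega(M)=\sum s_j\Omega(M-G)$.
\item[(b)] Let $E$ be a vertical prime divisor on a projective model $Y$ of $F$, and let $\delta\in(0,1)$ be rational. There are an ample $\bQ$-divisor $M$ on $Y$ and $\eta\in\mathbf B^0(M)$ with $1+\ord_E\eta+\ord_EM=\delta$.
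\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Koszul complex $0\to\cO(-M)\to\cO(-M+G)^m\to\cdots$ is exact. By \eqref{e-bhatt}, the map $\mathbf H^n(M)\to\mathbf H^n(M-G)^m$ is injective. Now dualise.

(b) Choose a $\bQ$-Cartier divisor $G\ge0$ with coefficient $1-\delta$ along $E$. Choose a closed point $y\in E$ near which $Y$ and $E$ are regular and $G=(1-\delta)E$. Let $H$ be very ample. As $k$ is algebraically closed, there are $s_1,\dots,s_n\in H^0(Y,H)$ that generate $\fm_y$ at $y$ and have finitely many common zeros, all closed. Take a Cartier divisor $N$ such that $N-G-nH$ is ample, and put $M=N-G$.

Let $\mathcal K(M)$ be the Koszul complex $\cO(-M)\to\dots\to\cO(-M+nH)$ of the $s_j$, in degrees $0,\dots,n$. Its cohomology is supported in the special fibre. By \eqref{e-bhatt}, the map $\varinjlim\mathbb H^n(Y',\mathcal K(M))\to\mathbf H^n(M)$ is injective.

Let $\xi$ generate the summand $\kappa(y)$ of $\mathbb H^n(Y,\mathcal K(N))$. Let $O\subset\bar F$ be the valuation ring of an extension of $\ord_y$, and let $x$ be a local equation of $E$. Map $\xi$ to $\mathbb H^n(Y',\mathcal K(M))$ and pull it back to $\Spec O$. Up to a unit we get $x^{1-\delta}\in O/\fm_yO$, which is non-zero. Hence $\xi$ has non-zero image in $\mathbf H^n(M)$, and so pairs non-trivially with some $\eta\in\mathbf B^0(M)$. Since $\xi$ is supported at $y$ and killed by $\fm_y$, the section $\eta$ generates $\omega_Y(N)$ at $y$. Therefore $\ord_E\eta+\ord_EN=0$.
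\end{proof}

For $\eta\in\omega_F$ put $w(\eta)=\frac1rw(\eta^r/\Theta)$. For a bounded valuation $w$, define
\[
A^+(w)=\sup\big\{-w(M)-w(\eta)\big\},
\]
where $M$ runs over the big and semiample $\bQ$-divisors on projective models of $F$, and $0\ne\eta\in\mathbf B^0(M)$. If $w$ is not bounded, put $A^+(w)=\infty$. By \eqref{e-trace}, $A^+\le A$ on divisorial valuations. By Lemma \ref{l-koszul}(b), equality holds for the vertical ones.

\subsection{The convexity theorem}\label{s-convex}

Let $\cE$ be a set of prime divisors on a model of $F$, with $\ord_E\Theta\le0$ for all $E\in\cE$. Put
\[
\cA=\{f\in F:\ord_Ef\ge0\text{ for all }E\in\cE\},
\]
and assume that $\cA$ has fraction field $F$. Choose a transcendence basis $x_1,\dots,x_d\in\cA$ of $F/K$. Choose $0\ne c\in\cA$ such that the derivations $\theta_l=c\,\partial/\partial x_l$ preserve $\cA$. This is possible because each $\partial/\partial x_l$ has finitely many poles on the model.

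We say that a function $\sigma$ on $F$ has \emph{cost at most $b$} if it is the minimum of finitely many sums $v_1+\dots+v_m$ of valuations, each with $\sum A^+(v_j)\le b$.

\begin{theorem}\label{t-convex}
Let $\sigma$ have cost at most $b$, and suppose that some valuation of $F$ is at least $\sigma$ on $\cA$. Let $\cM$ be the set of semivaluations $w$ on $\cA$ with $w\ge\sigma$. For every $0\ne h\in pc\cA$, the minimum of $w(h)$ on $\cM$ is attained at a valuation $w$ of $F$ with $A^+(w)\le b$.
\end{theorem}

\begin{proof}
For $f\in\cA$ put
\[
\cF(f)=\sup\Big\{\min_j\sigma(f_j): f=\sum f_j,\ f_j\in\cA\Big\}.
\]
Then $e^{-\cF}$ is a submultiplicative norm whose Berkovich spectrum is $\cM$. So $\cM$ is compact, and the spectral radius formula \cite[Theorem 1.3.1]{Ber} reads
\[
\rho(f):=\min_{w\in\cM}w(f)=\lim_{N\to\infty}\cF(f^N)/N.
\]

\step{Step 1: derivations.}
The valuations occurring in $\sigma$ are bounded. So there is $C$ with $\sigma(\theta_lf)\ge\sigma(f)-C+1$ for all $l$ and $f$. Let $\cM'\subset\cM$ be the closed subset defined by
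\begin{equation}\label{e-derivation}
w(\theta_lf)+C+w(p)\ge w(f)\qquad(f\in\cA,\ 1\le l\le d).
\end{equation}
We claim that $\cM'$ contains every pointwise minimal $w\in\cM$. This is clear if $w(p)=\infty$. Otherwise, consider
\[
w'(f)=\min_{j\ge0}\big\{w(\theta_l^jf)-w(j!)+j(C+w(p))\big\}.
\]
The $j$-th term is at least $\sigma(f)+j$. So $w'$ is the pullback of a Gauss valuation under the ring homomorphism $f\mapsto\sum\theta_l^jf\cdot t^j/j!$, and it belongs to $\cM$. As $w'\le w$, we get $w'=w$, and \eqref{e-derivation} follows. By Zorn's lemma, every $f\in\cA$ therefore attains its minimum $\rho(f)$ on $\cM'$.

Next, a semivaluation $w$ satisfying \eqref{e-derivation} and $w(pc)<\infty$ is a bounded valuation of $F$. Indeed, $\{w=\infty\}\cap R[x]$ is a prime ideal that is stable under all $\partial/\partial x_l$ and does not contain $p$. Hence it is zero. As $F$ is algebraic over $K(x)$, also $\{w=\infty\}=0$. Boundedness follows from \eqref{e-derivation} and the quotient rule.

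\step{Step 2: summation.}
For a finite set $\ff\subset F^\times$, define $M_\ff$ on a suitable model by $\cO(M_\ff)=\sum_{f\in\ff}f\cO$. A \emph{test triple} $(\ff,q,\eta)$ consists of a finite set $\ff\subset\cA\setminus0$ with $M_\ff$ big, an integer $q>0$, and $0\ne\eta\in\mathbf B^0(M_\ff/q)$. Then $\eta^r/\Theta\in\cA$ by \eqref{e-trace}. Clearing denominators shows that a bounded valuation $w$ has $A^+(w)\le b$ exactly when
\begin{equation}\label{e-test}
\tfrac1rw(\eta^r/\Theta)+b\ \ge\ \tfrac1q\min_{f\in\ff}w(f)
\end{equation}
for all test triples. We first prove \eqref{e-test} with $\rho$ in place of $w$.

Let $\lambda<\min_\ff\rho(f)$. For large $N$, each $f^N$ with $f\in\ff$ is a sum of elements of a set $\mathfrak e=\{e_1,\dots,e_m\}\subset\cA\setminus0$ with $\sigma(e_j)\ge N\lambda$. Then $\eta\in\mathbf B^0(\tau M_{\mathfrak e})$, where $\tau=1/(qN)$. Let $q'$ be large and divisible, and put $\delta=m/q'$. Applying Lemma \ref{l-koszul}(a) repeatedly to the sections $e_j^{1/q'}$, we obtain a finite sum
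\[
\eta=\sum_\beta\eta_\beta,\qquad\eta_\beta\in\mathbf B^0\Big(\delta M_{\mathfrak e}-\sum_j\beta_j\dv e_j\Big),
\]
with $\beta_j\ge0$ and $\sum\beta_j=\tau-\delta$. For every valuation $v$, the definition of $A^+$ gives
\[
v(\eta_\beta)+A^+(v)\ge\sum_j\beta_jv(e_j)+\delta\min_jv(e_j).
\]
Now $\eta^r/\Theta$ is a sum of terms $\eta_{\beta^1}\cdots\eta_{\beta^r}/\Theta$, which lie in $\cA$ by \eqref{e-trace}. Add the last inequality over the valuations in any one of the sums defining $\sigma$. This shows that each term has $\sigma\ge r(\lambda/q-b-C'\delta)$, with $C'$ independent of $q'$. Letting $q'\to\infty$, we get $\frac1r\cF(\eta^r/\Theta)+b\ge\lambda/q$. The claim follows because $\rho\ge\cF$.

\step{Step 3: the Shilov boundary.}
By compactness and Zorn's lemma, there is a minimal closed subset $\Sigma\subset\cM'$ on which every $f\in\cA$ attains the value $\rho(f)$. We show that all points of $\Sigma$ satisfy \eqref{e-test}.

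Otherwise there are a test triple and $\lambda\in\mathbb R$ such that, with $\zeta=\eta^r/\Theta$, the open set
\[
\cU=\big\{w\in\Sigma:\ w(f)>\lambda\text{ for }f\in\ff,\quad\tfrac1rw(\zeta)+b<\lambda/q\big\}
\]
is non-empty. By minimality, there is $g\in\cA$ with $\rho(g)<\infty$ whose minimum on $\Sigma$ is attained only in $\cU$. For $N\gg0$ and $f\in\ff$, we then have $\rho(g^{qN}f)\ge qN\rho(g)+\lambda$. Step 2, applied to the triple $(g^{qN}\ff,q,g^N\eta)$, yields
\[
\tfrac1r\rho(g^{rN}\zeta)+b\ge N\rho(g)+\lambda/q.
\]
Evaluating $g^{rN}\zeta$ at a point $w\in\cU$ with $w(g)=\rho(g)$ gives the opposite strict inequality. This is a contradiction.

Finally, choose $w\in\Sigma$ with $w(h)=\rho(h)<\infty$. Then $w(pc)<\infty$. So $w$ is a bounded valuation by Step 1, and $A^+(w)\le b$.
\end{proof}

\begin{remark}\label{r-inf}
For any $0\ne h\in\cA$, apply the theorem to $pch^N$ with $N\to\infty$. It follows that the infimum of $w(h)$ over the valuations $w\in\cM$ does not change if we impose $A^+(w)\le b$.
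\end{remark}

\subsection{Approximation by divisorial valuations}

The next result is what allows us to avoid resolution of singularities.

\begin{theorem}\label{t-approx}
Let $\cU$ be an open set of vertical valuations that contains one with $A^+<b$. Then $\cU$ contains a divisorial valuation with $A<b$.
\end{theorem}

\begin{proof}
Among the $w\in\cU$ with $A^+(w)<b$, choose one whose residue field has maximal transcendence degree $e$ over $k$. If $e=d$, then $w$ extends a Gauss valuation to a finite extension. So it is divisorial, and $A(w)=A^+(w)$. Suppose that $e<d$.

\step{Step 1: a relative curve.}
Choose a subfield $K\subset F_0\subset F$ of transcendence degree $d-1$, algebraically closed in $F$, whose residue field has transcendence degree $e$. Let $C$ be the smooth projective $F_0$-curve with function field $F$. Take an affine open $\Spec\cA\subset C$ so small that \S\ref{s-convex} applies with $c=1$. We also require that $\cU$ contain a neighbourhood of $w$ defined by the values of finitely many units of $\cA$. Put
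\[
\deg f=\max_{z\in C\setminus\Spec\cA}(-\ord_zf),\qquad\sigma_s=w-s\deg.
\]
There are $s_0>0$ and $b'<b$ such that $\sigma_s$ has cost at most $b'$ for $0\le s\le s_0$. Shrinking $s_0$, we may assume that every valuation that is at least $\sigma_{s_0}$ on $\cA$ lies in $\cU$. Any such valuation equals $w$ on $F_0$.

Let $\cF_s$ and $\rho_s$ be attached to $\sigma_s$ as above. In a decomposition $f=\sum f_j$, replace the terms of degree greater than $\deg f$ by their sum. This sum has degree at most $\deg f$, and $\min\sigma_s(f_j)$ does not decrease. So only terms of degree at most $\deg f$ matter, and
\[
|\rho_s(f)-\rho_{s'}(f)|\le|s-s'|\deg f.
\]
Also $\rho_s$ is non-increasing in $s$, and $\rho_0=w$.

\step{Step 2: there is $h\in\cA$ with $\rho_{s_0}(h)<w(h)$.}
Let $F'$ be the completed algebraic closure of $(F,w)$. Take $z\in\cA\setminus F_0$ and the $F_0$-derivation $\theta=d/dz$. As $w$ is bounded, $f\mapsto\sum\theta^jf\cdot t^j/j!$ maps $F$ to the analytic functions on a small closed disc over $F'$, and the Gauss valuation of this disc restricts to $w$. So $w$ is induced by a point $x_0$ of the Berkovich curve $C_{F'}^{\mathrm{an}}$. This point is not of type 1, because $z$ maps to $z+t$.

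Any two points not of type 1 are joined by a path of finite length. By the slope formula \cite[\S5]{BPR}, the slopes of $\log|f|$ along it are bounded by the number of poles of $f$. Join $x_0$ to such a point where $|z|$ is larger, and restrict to $F$. We get a path of valuations $w^\tau$ starting at $w$, with
\[
|w^\tau(f)-w^{\tau'}(f)|\le C'|\tau-\tau'|\deg f\qquad(0\neq f\in\cA).
\]
At the end of the path, the inequality $w^\tau\ge w$ on $\cA$ fails. Just after the last time at which it holds, we have $w^\tau\ge\sigma_{s_0}$, while $w^\tau(h)<w(h)$ for some $h\in\cA$.

\step{Step 3: a new residue.}
Choose $\lambda\in\bQ\cdot w(\varpi)$ strictly between $\rho_{s_0}(h)$ and $w(h)$. Let $s_1<s_0$ be the largest $s$ with $\rho_s(h)=\lambda$. For $s_1<s\le s_0$, Theorem \ref{t-convex} gives $w_s\ge\sigma_{s_0}$ with $w_s(h)=\rho_s(h)<\lambda$ and $A^+(w_s)\le b'$. By its proof, the $w_s$ satisfy \eqref{e-derivation} with one constant.

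Let $w'$ be a limit semivaluation of the $w_s$ as $s\downarrow s_1$. It satisfies \eqref{e-derivation} and $w'(p)=w(p)$, so it is a bounded valuation. Moreover $w'\in\cU$, $A^+(w')\le b'$, and $w'(h)=\lambda$.

Choose $g=h^m\varpi^{-j}$ with $m>0$ and $w'(g)=0$. Then $w_s(g)<0$. For any monic polynomial $\phi$ over the valuation ring of $F_0$, we have $w_s(\phi(g))=\deg\phi\cdot w_s(g)$, and hence $w'(\phi(g))=0$. So the residue of $g$ at $w'$ is transcendental over the residue field of $F_0$. This contradicts the maximality of $e$.
\end{proof}

\begin{corollary}\label{c-extend}
Let $\psi$ be a continuous function on an open set $\cU$ of vertical valuations. If $A\ge\psi$ at the divisorial points of $\cU$, then $A^+\ge\psi$ on $\cU$. In particular, if $\xi=d\log f_1\wedge\dots\wedge d\log f_d\neq0$, then for every vertical $w$
\begin{equation}\label{e-jacobian}
A^+(w)\ge\tfrac1rw(\Theta/\xi^r).
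\end{equation}
\end{corollary}

\begin{proof}
If $A^+(w)<b<\psi(w)$, apply Theorem \ref{t-approx} to $\{\psi>b\}$. For \eqref{e-jacobian}, note that $\ord_E\xi\ge-1$ for every prime divisor $E$ on a model $Y$. This follows from the natural map $\Omega^d_{Y/R}\to\omega_Y$ at the generic point of $E$.
\end{proof}

\section{Abundance in mixed characteristic}

\subsection{The cone and its strata}\label{s-setting}

Let $X$ be a model, projective over an affine $R$-scheme $T$ of finite type. Assume that $B\ge0$, that $(X,B+\varepsilon X_k)$ is lc for some $\varepsilon>0$, and that $L=r(K_X+B)$ is Cartier and nef, with $L_K$ semiample. Take $X\leftarrow Y\to Z$ and $D$ as in Lemma \ref{l-descent}. Increasing $r$, we may assume that $D$ is Cartier and that $L\sim D$ on $Y$.

By Fujita vanishing \cite[Theorem 1.5]{Klr}, there is a very ample $H$ on $X$ such that $H+mL$ is globally generated for all $m\ge0$. Put
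\[
P=\bar U(X)\times_X\Spec_X\bigoplus_{j\ge0}\cO(jH),\qquad P_Y=P\times_XY,\qquad Q=\bar U(Z),
\]
where $Q$ is formed using $D$. Let $N_H$ be the zero section of the second factor of $P$. On $P_Y$ we identify it with $\bar U(Y)$. Put $F=K(P)$ and
\[
\cA=H^0(P\setminus N_\infty,\cO)=\bigoplus_{m,j\ge0}H^0(X,mL+jH),\qquad S=H^0(Q\setminus N_\infty,\cO)\subset\cA.
\]
Write $\deg=-\ord_{N_\infty}$, and let $S_{\le m}$ be the set of elements of $S$ of degree at most $m$. There is $\Theta\in\omega_F^{\otimes r}$ with
\[
-\dv_P\Theta=r(B+N_H+N_0+N_\infty)+N_0-N_\infty\ \ge0.
\]
So \S\ref{s-convex} applies to $\cA$.

Fix a closed point $t\in T_k$. Let $\cV$ be the open set of valuations of $F$ whose centre lies in $N_H$ and over $t$. They have centres on $P_Y$ and on $Q$. By Lemma \ref{l-basechange}(a) and Corollary \ref{c-extend},
\begin{equation}\label{e-lc}
A^+(w)\ge\varepsilon w(\varpi)-\tfrac1rw(N_0)\qquad(w\in\cV).
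\end{equation}
Suppose that $w'\in\cV$ has $w'(N_\infty)=0$, and let $\alpha\geq 0$. Then for any valuation $w$,
\begin{equation}\label{e-centre}
w\ge w'-\alpha\deg\ \text{ on }\cA\quad\Longrightarrow\quad w\in\cV\ \text{ and }\ w(N_\infty)\le\alpha.
\end{equation}
Indeed, $w$ is positive on $\fm_t$, so it has a centre on $X_t$. Now evaluate $w$ on sections of $H+mL$ that do not vanish there, first for $m=0$ and then for $m\to\infty$.

The \emph{strata} of $Z$ are $Z$ itself and the closures of the images of the lc centres of $(X_K,B_K)$. The strata of $Q$ are their preimages. There are finitely many. For each stratum $V\subset Q$ there is a prime divisor $E_V$ over $P_Y$, with $A(E_V)=0$, whose centre lies in $N_H$ and maps onto $V$. For $V=Q$ take $N_H$. Otherwise, blow up the intersection of $N_H$ with the preimage of an lc place.

\begin{lemma}\label{l-limit}
Let $(w_i)$ be a family in $\cV$ on which $A^+(w_i)$, $w_i(N_0)$ and $w_i(N_\infty)$ are bounded above. There is a stratum $V\subset Q$ with the following properties.
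\begin{enumerate}
\item[(a)] For $f\in\cO_{Q,V}$, the limit $\lim w_i(f)$ is finite if $f$ is a unit, and $+\infty$ otherwise. Almost all $w_i$ are centred in $V$.
\item[(b)] Suppose that $z_1,\dots,z_e\in\cO_{Q,V}$ have algebraically independent residues over $K$. Then the $\partial/\partial z_j$ extend to derivations of $F$ with $\lim\|\partial/\partial z_j\|_{w_i}<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e-lc}, the $w_i(\varpi)$ are bounded. So $\{f:\lim w_i(f)>-\infty\}$ is a valuation ring containing $K$. It contains the coordinate ring of an affine chart of $P$ on which almost all $w_i$ are centred. Hence it has a centre $\zeta$ on $P\times_XX'$, where $X'$ is a log resolution of $(X_K,B_K)$. By hypothesis, $\zeta\notin N_0\cup N_\infty$.

Choose \'etale coordinates $y_1,\dots,y_d$ at $\zeta$ as follows. The first $m$ form a regular system of parameters adapted to the snc divisor $\dv\Theta$, and the others lift a transcendence basis of $\kappa(\zeta)$. With $\xi=\bigwedge d\log y_j$, we have
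\[
\Theta=u\prod_{j\le m}y_j^{ra_j}\cdot\xi^r,
\]
where $u$ is a unit and $a_j\ge0$ is the log discrepancy of $(y_j=0)$. Since $w_i(y_j)\to\infty$ for $j\le m$, inequality \eqref{e-jacobian} forces $a_j=0$ for all $j\le m$. So $\zeta$ maps to the generic point of a stratum $V$. This proves the first assertion of (a). For the second, apply the first to generators of the ideal of $V$ on an affine chart containing almost all centres.

For (b), include the $z_j$ among $y_{m+1},\dots,y_d$. Apply \eqref{e-jacobian} with $y_j$ replaced by an arbitrary $f$. This gives $\|y_j\partial/\partial y_j\|_{w_i}\le A^+(w_i)-\frac1rw_i(u)$, and $u$ and the $z_j$ are units at $\zeta$.
\end{proof}

\subsection{Leaves are confined}

We keep the setting of \S\ref{s-setting}.

\begin{proposition}\label{p-confined}
Let $x\in U(Y_t)$ be a closed point, and let $v$ be a divisorial valuation of $F$ centred at $x\in P_Y$. For $\alpha>0$, let $\Lambda_\alpha$ be the set of closed points $y\in U(Y_t)\subset P_Y$ for which there is $C_y$ with
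\[
v\le\alpha\deg+C_y\ord_y\quad\text{on }\cA\setminus 0.
\]
Then $\Lambda_\alpha$ is confined for some $\alpha>0$.
\end{proposition}

\begin{proof}
By Lemma \ref{l-curve}, $\Lambda_\alpha$ is a union of leaves. So it is a union of fibres of $\bar U(Y_t)\to Q_t$, and we identify it with its image. We call a subvariety of $Q_t$ \emph{crossing} if it meets $N_\infty$ without being contained in it.

Suppose that the statement fails. Let $V$ be a minimal stratum such that no $\Lambda_\alpha\cap V$ is confined, and let $V^-$ be the union of the strata strictly contained in $V$. There is a closed confined set $\Xi\subset Q_t$ that contains $N_0\cap Q_t$, and contains $\Lambda_\alpha\cap V^-$ for all small $\alpha$. The closures of the $\Lambda_\alpha\cap V$ stabilise as $\alpha\to0$. So there is a crossing subvariety $W\subset V$ in which every $\Lambda_\alpha\cap W$ is dense. Put $e=\dim V_K$.

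\step{Step 1: valuations at general points of $W$.}
Lemma \ref{l-flag} gives an snc point $\gamma\in E_V$ of codimension two over the generic point of $W$. Let $y_1,y_2$ be adapted parameters at $\gamma$, with $E_V=(y_1=0)$. Let $G$ be the closure of $\gamma$, and put $u(f)=\ord_\gamma(f|_{E_V})$.

Consider the directed set of pairs $i=(G_i,l_i)$, where $G_i\subset G$ is a small dense open set and $l_i$ is a positive integer. Fix an ultrafilter containing its tails, and put $\alpha_i=1/l_i$. Choose a closed point $\gamma_i\in G_i$ over $\Lambda_{\alpha_i}$. Complete $y_1,y_2$ to a regular system of parameters at $\gamma_i$, and let $u_i$ be the monomial valuation with weights $(l_i,1,\dots,1)$.

Then $u_i\in\cV$, $u_i\ge0$ on $\cA$, and $A(u_i)$ is independent of $i$. If $f\in S$ vanishes on $V$, then $u_i(f)\ge l_i$. Otherwise $u_i(f)=u(f)$ for almost all $i$. By the choice of $\gamma_i$, there is $c_i$ with
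\begin{equation}\label{e-dominate}
v-\alpha_i\deg\le c_iu_i\quad\text{on }\cA\setminus 0.
\end{equation}
Let $q_i\in V$ be the image of $\gamma_i$. For $1\le\lambda\le l_i$, the module $S/\{u_i\ge\lambda\}$ is a subquotient of $\cO_{V,q_i}/\fm^{\lceil\lambda\rceil}$. Locally $V$ is open in a finite scheme over $\mathbb A^e_R$. So there is $C_1$, independent of $i$, such that
\begin{equation}\label{e-length}
\operatorname{length}_R\big(S/\{u_i\ge\lambda\}\big)\le C_1\lambda^{e+1}\qquad(1\le\lambda\le l_i).
\end{equation}

\step{Step 2: moving towards $v$.}
For $0<\tau\le1$, the functions
\[
\sigma_{i,\tau}=u_i+\tau(v-\alpha_i\deg)
\]
have cost at most some $a$ that is independent of $i$ and $\tau$. Since $D_K$ is ample, there is a homogeneous $h\in S$ of positive degree that vanishes on $V^-$ but not on $V$. There is also a finite set $\mathfrak q\subset S$ that cuts out $V_K$ away from $N_0\cup N_\infty$.

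We can choose $b>u(h)$ with the following property:
\begin{quote}
every $w\in\cV$ with $A^+(w)\le a$ and $w(N_0)=w(N_\infty)=0$, which is greater than $b$ on $\mathfrak q\cup\{h\}$, is centred in $V^-$.
\end{quote}
Otherwise Lemma \ref{l-limit}(a), applied to counterexamples with $b\to\infty$, would put almost all of their centres in a stratum strictly contained in $V$.

Let $\phi_i(\tau)$ be the infimum of $w(h)$ over the valuations with $w\ge\sigma_{i,\tau}$ on $\cA$. By \eqref{e-dominate}, $\phi_i(\tau)\le(1+c_i\tau)u_i(h)$. As $\sigma_{i,2\tau}\le2\sigma_{i,\tau}$, we also have $\phi_i(2\tau)\le2\phi_i(\tau)$. For almost all $i$, there is thus a largest $\tau_i\in\{1,\frac12,\frac14,\dots\}$ with $\phi_i(\tau_i)\le2b$, and $\phi_i(\tau_i)>b$ if $\tau_i<1$. Remark \ref{r-inf} provides valuations $w_i\ge\sigma_{i,\tau_i}$ with
\[
A^+(w_i)\le a,\qquad w_i(h)\le2b+1,\qquad w_i(h)>b\ \text{ if }\tau_i<1.
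\]
In particular,
\begin{equation}\label{e-lower}
w_i\ge u_i-\alpha_i\deg\quad\text{on }\cA.
\end{equation}
By \eqref{e-centre}, $w_i\in\cV$ and $w_i(N_\infty)\to0$. As $h$ has positive degree, $w_i(N_0)\le2b+1$. So Lemma \ref{l-limit} applies to $(w_i)$. The stratum it produces is $V$, because $w_i(\mathfrak q)\to\infty$ while $w_i(h)$ is bounded.

\step{Step 3: finite colength.}
Choose an ample $H_Z$ on $Z$ with $H_Z+mD$ globally generated for all $m\ge0$. Choose an effective divisor in some $|m_0D-H_Z|$ whose preimage does not contain $V$, and let $\Phi$ be the sum of this preimage and $m_0N_0$. Put
\[
I=H^0\big(Q\setminus N_\infty,\cO(-\Phi)\big)\subset S.
\]
For a subvariety $W'\subset Q_t$, let $I_{W'}$ be the submodule of elements that vanish on $W'$ as sections of $\cO(-\Phi)$. We use two facts.
\begin{enumerate}
\item[(i)] For $m\ge m_0$, the divisor $mN_\infty-\Phi$ is globally generated. So near any given point of $N_\infty$, some element of $I$ has divisor $\Phi-mN_\infty$. In particular, $I/I_{W'}$ has infinite length if $W'$ is crossing.
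\item[(ii)] If $W'$ is confined, then the sections in $I$ that vanish to any given order along $W'$ have finite colength.
\end{enumerate}
We claim that for every $M$ the submodule
\[
J_M=\{f\in I:\lim w_i(f)>M\}
\]
has finite colength in $I$. If $\tau_i=1$ for almost all $i$, then $\lim w_i\ge v$ on $S$. The claim follows because $v$ is centred at a closed point.

Assume instead that $\tau_i<1$ for almost all $i$. Then almost all $w_i$ are centred in $\Xi\cup N_\infty$. Indeed, suppose that the centre is not in $N_0\cup N_\infty$. It lies in $V^-$ by the choice of $b$. Moreover $v\le\alpha_i\deg+w_i/\tau_i$, so by Lemma \ref{l-izumi} its closed specialisations outside $N_\infty$ lie in $\Lambda_{\alpha_i}$.

Let $\nu$ and $\nu_1$ be the Krull valuations with rings
\[
\{f:w_i(f)\ge0\text{ for almost all }i\}\ \subset\ \{f:\lim w_i(f)\ge0\}.
\]
They have finite rank. We regard their centres on $Q$ as subvarieties. The centre of $\nu$ lies in $\Xi\cup N_\infty$, so it is not crossing. The centre $W_1$ of $\nu_1$ lies in $Q_t$ by \eqref{e-lower}, and it is not contained in $N_\infty$. If $W_1$ is confined, the claim follows from (ii).

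Suppose that $W_1$ is crossing. Let $\nu_2$ be the finest valuation between $\nu_1$ and $\nu$ whose centre $W_2$ is crossing. The next finer one induces a real valuation $\mu$ of $k(W_2)$, whose centre $W_3$ is either contained in $N_\infty$ or confined. Let $f_0$ be a local equation of $\Phi$ at the centre of $\nu$. Then $\mu(f/f_0)$ takes infinitely many values as $f$ runs over $I\setminus I_{W_2}$. This follows from (i) if $W_3\subset N_\infty$, and from (i) and (ii) if $W_3$ is confined.

All such $f$ have $\lim w_i(f)=\lambda_1$, where $\lambda_1=\lim w_i(\Phi)$ is finite by Lemma \ref{l-limit}(a). Choose $l$ of them with distinct values of $\mu$, and let $m$ bound their degrees. For almost all $i$, their values under $w_i$ are distinct and less than $\lambda_1+1$. On the other hand, by \eqref{e-lower}, for almost all $i$ every $f\in S_{\le m}$ with $u_i(f)\ge\lambda_1+2$ has $w_i(f)\ge\lambda_1+1$. So \eqref{e-length} gives $l\le C_1(\lambda_1+2)^{e+1}$. This is absurd for large $l$, and the claim is proved.

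\step{Step 4: counting lengths.}
Choose $z_1,\dots,z_e\in\varpi S$ that are algebraically independent on $V_K$, and put $\fn=(\varpi,z)\subset R[z]$. By \eqref{e-lower}, $w_i(\fn)\ge\frac12$ for almost all $i$. By Lemmas \ref{l-limit} and \ref{l-polynomial}, there is $C_2\ge1$ such that, for almost all $i$,
\begin{equation}\label{e-uniform}
w_i\le C_2\ord_\fn\quad\text{on }R[z].
\end{equation}
Let $M$ be a large integer. By Step 3 and (i), there is $s\in J_M\setminus I_W$. Its value $\lambda_0=u(s)=u(\Phi)$ is finite and independent of $M$. Put $m=M\max_j\deg z_j$. Fix one index $i$ that satisfies \eqref{e-uniform} and
\[
u_i(s)=\lambda_0,\qquad w_i(s)\ge M,\qquad l_i\ge M(1+\lambda_0),\qquad l_i\ge m+M\deg s.
\]
Multiplication by $s$ gives injections $S^{(0)}\to S^{(1)}\to\dots\to S^{(M)}$, where
\[
S^{(j)}=S_{\le m+j\deg s}\big/\{u_i\ge M+j\lambda_0\}.
\]
By \eqref{e-length}, one of these $M$ maps has a cokernel of length at most $C_1(1+\lambda_0)^{e+1}M^e$.

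Let $f\in R[z]$ be a polynomial of degree at most $M$ that maps to zero in this cokernel. Then $f=f'+sf''$, where $u_i(f')\ge M$ and $f',f''\in S_{\le l_i}$. By \eqref{e-lower}, $w_i(f)\ge M-1$. By \eqref{e-uniform}, $f\in\fn^l$ with $l=\lceil(M-1)/C_2\rceil\le M$. The polynomials of degree at most $M$ surject onto $R[z]/\fn^l$. Therefore
\[
\binom{l+e}{e+1}=\operatorname{length}R[z]/\fn^l\le C_1(1+\lambda_0)^{e+1}M^e.
\]
The left side grows like $M^{e+1}$, so this fails for large $M$.
\end{proof}

\begin{corollary}\label{c-normal}
In the setting of \S\ref{s-setting}, $L$ is semiample.
\end{corollary}

\begin{proof}
Take $x$, $v$ and $\alpha$ as in Proposition \ref{p-confined}. By Izumi's theorem, $v\le C\ord_x$. So $\Lambda_\alpha$ contains the leaf of $x$. By Lemma \ref{l-curve}, it also contains the closed points of $\Gamma\setminus N_\infty$ for every curve $\Gamma\subset\bar U(Y_t)$ with $C(N_\infty\cdot\Gamma)<\alpha\mult_x\Gamma$. Proposition \ref{p-criterion}(b) shows that $L$ is semiample on $Y_t$, for every closed $t\in T_k$. By Theorem \ref{t-known}(d) it is semiample on $Y$, and hence on the normal scheme $X$.
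\end{proof}

\subsection{The semi-log canonical case}

To glue, we need to know that strata do not acquire new intersections in the special fibre. The \emph{branches} at a closed point $z\in Z_k$ are the irreducible components of the preimages of the strata in $\Spec\cO^h_{Z,z}$.

\begin{lemma}\label{l-branch}
In the setting of \S\ref{s-setting}, suppose that $Y=X$ and that $X\to Z$ is the semiample contraction of $L$. At every closed point $z\in Z_k$ there is a branch contained in all the others.
\end{lemma}

\begin{proof}
Replace both $Z$ and $T$ by an affine \'etale neighbourhood of $z$ on which $D$ is trivial and the strata through $z$ are unibranch at $z$. Then $Q=Z\times\mathbb P^1$, and we take $t=z$. Let $V_1,V_2$ be strata of $Q$ through $q=(z,1)$. It suffices to find a stratum through $q$ inside $V_1\cap V_2$.

Let $v$ be a divisorial valuation centred at a closed point of $N_H$ over $q$. The centre of each $E_{V_j}$ meets the fibre of $N_H$ over $q$, which is complete and connected. By Lemmas \ref{l-izumi} and \ref{l-curve}, $\ord_{E_{V_j}}\le Cv$ on $\cA$. So Theorem \ref{t-convex} gives, for each $i\in\mathbb N$, a valuation with
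\[
w_i\ge v+i(\ord_{E_{V_1}}+\ord_{E_{V_2}})\ \text{ on }\cA,\qquad A^+(w_i)\le A(v).
\]
These valuations lie in $\cV$ by \eqref{e-centre}, and they are centred at $q$. The stratum provided by Lemma \ref{l-limit}(a) contains $q$ and lies in $V_1\cap V_2$.
\end{proof}

\begin{theorem}\label{t-abundance}
Let $R$, $\pi\colon X\to T$ and $(X,B)$ be as in Theorem \ref{t-main}, satisfying $(*)$. If $K_X+B$ is $\pi$-nef and $K_{X_K}+B_K$ is $\pi_K$-semiample, then $K_X+B$ is $\pi$-semiample.
\end{theorem}

\begin{proof}
Semiampleness is local on $T$ and descends along faithfully flat base change. So, by Lemma \ref{l-basechange}(b), we may assume that $R$ is as in \S\ref{s-notation} and that $T$ is affine. Let $L=r(K_X+B)$, with $r$ sufficiently divisible. By Corollary \ref{c-normal}, $L$ is semiample on the normalisation $X^\nu$. By Proposition \ref{p-criterion}(a) and Theorem \ref{t-known}(d), it remains to show that the leaves of $U(X_t)$ are confined, for closed $t\in T_k$. Leaves meeting $N_0$ are contained in it. So we work in the complement of $N_0$ in $U(\,\cdot\,)$, which we denote by a superscript $\times$.

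Let $\Sigma$ be the normalisation of the conductor divisor of $X^\nu$. It is flat over $R$ by $(*)$. Thus the nodes of $X$ have characteristic zero, and $\Sigma$ has an involution over $X$ that exchanges their two branches. This gives two finite $X$-morphisms $\Sigma\to X^\nu$. Let $X^\nu\to Z$ and $\Sigma\to Z_\Sigma$ be the semiample contractions of $L$. We obtain finite maps
\[
n_1,n_2\colon Z_\Sigma^\times\to Z^\times,
\]
which generate an equivalence relation on geometric points. Its classes in $Z^\times(\bar K)$ are finite. Indeed, since $L_K$ is semiample, they lie in the fibres of the quasi-finite map $Z^\times_K\to\Spec\bigoplus_m H^0(X_K,mL)$.

We claim that the classes in $Z^\times(k)$ are finite too. Define strata on $Z_\Sigma$ using the different on $\Sigma_K$, which is invariant under the involution \cite[Proposition 5.12]{Kol13}. Over $K$, each $n_j$ maps strata onto strata, and the irreducible components of the preimage of a stratum are strata \cite[Corollary 4.42]{Kol13}. By Lemma \ref{l-branch}, there is a smallest branch $\beta_q$ at each $q\in Z^\times(k)$.

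Let $q'\in Z^\times_\Sigma(k)$ and put $q_j=n_j(q')$. The henselisation at $q'$ is irreducible, because $Z_\Sigma$ is normal. Its image under $n_1$ is a branch at $q_1$, and so contains $\beta_{q_1}$. Choose an irreducible closed subset $\beta$ of this henselisation that maps onto $\beta_{q_1}$. Then $\beta$ is a branch at $q'$. Hence $n_2(\beta)$ is a branch at $q_2$, and it contains $\beta_{q_2}$. Thus $\dim\beta_{q_1}\ge\dim\beta_{q_2}$. By symmetry equality holds, and $n_2(\beta)=\beta_{q_2}$.

Let $\bar R$ be the valuation ring of $\bar K$. We have shown that every $\bar R$-point of $\beta_{q_1}$ is equivalent to an $\bar R$-point of $\beta_{q_2}$, and conversely. Fix $q$, and fix an $\bar R$-point of $\beta_q$, which exists because $\beta_q$ is flat over $R$. Every $k$-point equivalent to $q$ is then the specialisation of a point in one finite class of $Z^\times(\bar K)$. This proves the claim.

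Since $X$ is $S_2$, its henselian local rings are connected in codimension one. So two closed points of $(X^\nu)^\times$ over the same point of $X^\times_t$ have equivalent images in $Z^\times$. Complete curves in $X_t^\times$ lift to $(X^\nu)^\times$, and the lifts are contracted in the quasi-affine scheme $Z^\times$. By the claim, every leaf of $X^\times_t$ lies in the image of finitely many fibres of the proper map $(X^\nu)^\times\to Z^\times$. It is therefore confined.
\end{proof}

\section{Applications to locally stable families}

Log abundance in characteristic zero states that $K_X+B$ is semiample if it is nef and $(X,B)$ is a projective lc pair with $\bQ$-boundary over an algebraically closed field of characteristic zero. This is \cite{KMM} in dimension three, and the main theorem of the preprint \cite{OAI} in general. We use it only in this section, and only in dimensions up to $\dim X_K$.

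\begin{corollary}\label{c-abundance}
Let $R$, $\pi\colon X\to T$ and $(X,B)$ be as in Theorem \ref{t-main}, satisfying $(*)$. If $K_X+B$ is $\pi$-nef, then it is $\pi$-semiample. In particular, if $r(K_X+B)$ is Cartier, the $\cO_T$-algebra $\bigoplus_{m\ge0}\pi_*\cO_X(mr(K_X+B))$ is finitely generated.
\end{corollary}

\begin{proof}
By Theorem \ref{t-abundance}, we need only relative abundance for slc pairs over $\bar K$. This follows from log abundance by a standard induction on the dimension. Relative semiampleness descends from the normalisation \cite[Theorem 1.4]{HX16}, so we may pass to a $\bQ$-factorial dlt model. There the log canonical divisor is relatively nef, and it is relatively abundant by log abundance on the generic fibre. By induction, it is relatively semiample on the reduced part of the boundary. By \cite[Theorem 1.1]{Fuj}, these three properties imply that it is relatively semiample.
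\end{proof}

\begin{corollary}
Let $R$ be a DVR of mixed characteristic with perfect residue field $k$. Let $X$ be flat and projective over $R$, and let $B$ be a $\bQ$-boundary such that $(X,B+X_k)$ is slc. If $(K_X+B)|_{X_k}$ is nef, then $K_X+B$ is semiample, and hence so is $(K_X+B)|_{X_k}$.
\end{corollary}

\begin{proof}
Condition $(*)$ holds with $\varepsilon=1$, and nefness over $R$ is tested on the closed fibre. Apply Corollary \ref{c-abundance} with $T=\Spec R$.
\end{proof}

\end{document}
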